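# Packing trees in random graphs with optimal degree bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider trees of maximum degree at most $\Delta$ with at most $(1-\varepsilon)pn^2/2$ edges in total. We show that with high probability they pack into $G_{n,p}$ when $np\ge C\Delta\log n$, even if all of them are spanning. If each has at most $(1-\varepsilon)n$ vertices, then $np\ge C(\Delta+\log n)$ suffices. The case $p=1$ gives the approximate tree packing conjecture for trees of linear maximum degree. The main tool is a sequential version of the spread threshold theorem, in which the logarithmic factor is paid only once.

## 1. Introduction

Graphs *pack* into $G$ if $G$ contains edge-disjoint copies of them. "Whp" means with probability tending to $1$ as $n\to\infty$. Throughout, $\varepsilon>0$ is fixed, while $p\le1$ and the integer $\Delta\ge2$ may depend on $n$.

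### Previous results

Ferber and Samotij [FS] proved that $(1-\varepsilon)np/2$ given trees of maximum degree at most $\Delta$ whp pack into $G_{n,p}$ in each of the following cases.

- The trees are spanning, $np\ge(\log n)^{36}$ and $\Delta\le(np)^{1/6}/(\log n)^6$.
- The trees are spanning, $(\log n)^{12}\le np\le n^{1/3}$ and $\Delta\le (np)^{1/2}/(\log n)^6$.
- The trees have at most $(1-\varepsilon)n$ vertices, $np\gg(\log n)^2$ and $\Delta\le c\,np/\log n$.

To our knowledge these remain the best general results for sparse random graphs.

For dense quasirandom hosts, Allen, Böttcher, Hladký and Piguet [ABHP] obtained approximate packings of spanning trees, and of other graphs of bounded degeneracy, with $\Delta\le cn/\log n$. Under the same bound, Allen, Böttcher, Clemens, Hladký, Piguet and Taraz [A+] proved Gyárfás's tree packing conjecture for large $n$. Both [FS] and [A+] identify the factor $1/\log n$ as the limit of their methods.

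Results without a degree bound concern special families. These include copies of a single tree, as in Ringel's conjecture [MPS, KS], and the $cn$ largest trees in Gyárfás's conjecture [JM].

### New results

**Theorem 1.** *For every $\varepsilon>0$ there is $C$ such that the following holds. Let $T_1,\dots,T_N$ be trees with at most $n$ vertices, maximum degree at most $\Delta$, and $\sum_s e(T_s)\le(1-\varepsilon)pn^2/2$. If*
$$np\ge C\Delta\log n,$$
*then whp they pack into $G_{n,p}$.*

**Theorem 2.** *If every $T_s$ has at most $(1-\varepsilon)n$ vertices, the conclusion of Theorem 1 holds whenever*
$$np\ge C(\Delta+\log n).$$

Theorem 1 packs almost the whole random graph at the density where the theorem of Frankston, Kahn, Narayanan and Park [FKNP] supplies one copy of one tree. It is best possible up to the constant in two ranges.

- For bounded $\Delta$, connectivity requires $np\ge(1-o(1))\log n$.
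- For $n^{-1+\Omega(1)}\le p\le1/2$, there are spanning trees of maximum degree $O(np/\log n)$ that whp do not appear in $G_{n,p}$ at all [K].

We do not claim that the dependence on $\Delta$ is optimal when $\Delta=n^{o(1)}$; compare [CLZ].

In Theorem 2 the degree bound is optimal up to the constant for every admissible $p$, since whp $\Delta(G_{n,p})\le2np$. It confirms the suggestion in [FS, Section 6] that degrees of order $np$ can be reached. We do not claim that the term $\log n$ is necessary. Taking $p=1$ gives the following.

**Corollary.** *For every $\varepsilon>0$ there is $c>0$ such that, for large $n$, any trees $T_1,\dots,T_{\lfloor(1-\varepsilon)n\rfloor}$ with $|T_i|=i$ and $\Delta(T_i)\le cn$ pack into $K_n$.*

Janzer and Montgomery [JM] proposed a linear degree bound as the next step for this approximate form of Gyárfás's conjecture. (The preprint [CCG] claims the full conjecture. Unlike the conjecture, Theorem 2 does not prescribe the orders of the trees.)

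### The main tool

Let $X$ be a finite set, and let $X_p$ be its $p$-random subset. Given $\mathbf q:X\to(0,\infty)$, a family $\mathcal H\subseteq2^X$ is *$\mathbf q$-spread* if it has a random member $A$ with $\Pr(S\subseteq A)\le\prod_{x\in S}\mathbf q(x)$ for all $S\subseteq X$.

**Theorem 3.** *There is an absolute constant $C_*$ with the following property. Let $K,\ell\ge2$ be integers, let $q>0$, and let $w_1,\dots,w_M:X\to\{1,\dots,K\}$. For each $i\le M$ and all $A_1,\dots,A_{i-1}\subseteq X$, let $\mathcal H_i(A_1,\dots,A_{i-1})$ be a $qw_i$-spread family of sets of size at most $\ell$. Suppose that*
$$1\ge p\ge C_*\,q(\log K)^2\Big(\max_{x}\sum_i w_i(x)+K\log\ell\Big).$$
*Then with probability at least $1-1/\ell$ there are $A_1,\dots,A_M\subseteq X_p$ with $A_i\in\mathcal H_i(A_1,\dots,A_{i-1})$ for all $i$.*

When $w_i\equiv1$, this needs density $O(q(M+\log\ell))$. Repeated use of [FKNP] needs density of order $qM\log\ell$.

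Section 2 proves Theorem 3 using the minimal fragments of Park and Pham [PP]. Section 3 proves Theorem 2 by modifying the clock process of [FS], which builds on the online sprinkling of Ferber and Vu [FV]. Sections 4 and 5 prove Theorem 1. As in [FS], we cut each tree into a large and a small part. The small parts are then packed by Theorem 3.

**Conventions.** We assume $n$ is large. For constants, $a\ll b$ means that $a$ is sufficiently small in terms of $b$. We use Chernoff's bound in this form: if each of $t$ indicators has conditional probability at most $\pi$ given the previous ones, their sum exceeds $2t\pi$ with probability at most $e^{-t\pi/3}$.

## 2. Proof of Theorem 3

For a family $\mathcal F$ and a set $W$, let $\mathcal F/W$ be the family of inclusion-minimal members of $\{S\setminus W:S\in\mathcal F\}$. The next lemma is the counting argument of [PP].

**Lemma 4.** *Suppose the members of $\mathcal F$ have size at most $m$. Let $W$ be $\rho$-random and let $\theta=\rho/(1-\rho)$. Then $\mathbb E\sum_{F\in\mathcal F/W}\theta^{|F|}\le2^m$.*

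*Proof.* For $F\in\mathcal F/W$ put $Z=W\cup F$, so that $\Pr(W)\theta^{|F|}=\Pr(Z)$. The set $Z$ contains a member of $\mathcal F$. Fix one, $S_Z$, depending only on $Z$. Then $S_Z\setminus W\subseteq F$, so minimality gives $F=S_Z\setminus W\subseteq S_Z$. Hence each $Z$ arises from at most $2^m$ pairs $(W,F)$. ∎

We run the fragmentation processes for the different families on overlapping random sets. They are staggered so that each stage of a process overlaps only much later stages of its predecessors, where those select few elements.

### 2.1 The process

Let $X'=X\times[K]$ and $X_i=\{(x,b):b\le w_i(x)\}$. Replace each member $A$ of each $\mathcal H_i(\cdot)$ by all its *lifts*, obtained by choosing one $(x,b)\in X_i$ for every $x\in A$. Choosing the lift uniformly shows that the lifted families are $q$-spread. Put
$$\theta=32q,\qquad \rho=\frac{\theta}{1+\theta},\qquad R=16+\lceil\log_2K\rceil,\qquad r=\lceil\log_2(2RK)\rceil,$$
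$$k=\lfloor\log_2\ell\rfloor,\qquad f=\lceil M/K+\log_2\ell\rceil,\qquad \eta=2^{2-R}.$$
Let $\Omega$ consist of the triples $(z,a,c)$ with $z\in X'$, $c\in[R]$, and $a$ an integer satisfying
$$1\le a\le(r+1)\big(|\{i:z\in X_i\}|+f\big)+(M+f)/K+k.$$
Let $W$ be a $\rho$-random subset of $\Omega$. Since $M\le\sum_iw_i(x)$, the number of triples above $x\in X$ is $O\big(Rr(\sum_iw_i(x)+K\log\ell)\big)$. So for large $C_*$, the projection of $W$ to $X$ can be coupled to lie inside $X_p$.

We make *attempts* $t=1,2,\dots$ until there have been $M$ successes or $f$ failures. We maintain a set $U$, initially $W$. Suppose the attempts before $t$ have produced $A_1,\dots,A_{i-1}$. Put $X^t=X_i$, and for $z\in X^t$ and $0\le j\le k$ define
$$a_t(z)=(r+1)\,|\{t'\le t:z\in X^{t'}\}|+\lfloor t/K\rfloor,$$
$$Y_{t,j}=\{(z,\,a_t(z)+k-j,\,c):z\in X^t,\ c\in[R]\}\subseteq\Omega .$$
For fixed $t$, the blocks $Y_{t,j}$ are disjoint. Let $U_{j,c}=\{z\in X^t:(z,a_t(z)+k-j,c)\in U\}$.

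Start with $\mathcal F_{k+1}$ equal to the lifted family $\mathcal H_i(A_1,\dots,A_{i-1})$. For $j=k,k-1,\dots,0$, let $c_j$ be the first $c\in[R]$ such that
$$\sum_{F\in\mathcal F_{j+1}/U_{j,c}}\theta^{|F|}\le8^{2^j}.\tag{1}$$
If there is none, the attempt *fails at level $j$* and leaves $U$ unchanged. Otherwise, obtain $\mathcal F_j$ from $\mathcal F_{j+1}/U_{j,c_j}$ by discarding all sets of size at least $2^j$.

Suppose no level fails. By (1), the discarded sets satisfy
$$\sum q^{|F|}\le\sum_{j\ge0}(8/32)^{2^j}<1.$$
By spreadness, some member of $\mathcal F_{k+1}$ contains no discarded set. By downward induction it contains a member of every $\mathcal F_j$. Hence $\mathcal F_0=\{\emptyset\}$.

Put $F_0=\emptyset$. Let $F_{j+1}$ be the first member of $\mathcal F_{j+1}$, in a fixed order, with $F_{j+1}\setminus U_{j,c_j}=F_j$. The attempt *succeeds*, and $A_i$ is the projection of $F_{k+1}$. We remove from $U$ its subset
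$$B=\{(z,\,a_t(z)+k-j,\,c_j):0\le j\le k,\ z\in F_{j+1}\setminus F_j\}.$$

We will prove that

> (∗) any fixed pattern of successes and failures that ends with the $f$-th failure occurs with probability at most $\eta^f$.

There are at most $\binom{M+f}{f}\le(e(K+1))^f$ such patterns. So (∗) gives $M$ successes with probability at least $1-2^{-f}\ge1-1/\ell$, which proves the theorem.

### 2.2 Proof of (∗)

Fix the pattern. It determines all the sets $X^t$ and $Y_{t,j}$. Let $f_t$ be its number of failures up to attempt $t$.

A *history* $h=(B_1,\dots,B_t)$ lists the removed sets, with $\emptyset$ at each failure. Write $|h|=\sum|B_{t'}|$. Let $E_h$ be the set of values of $U$ after attempt $t$, over all $W$ whose first $t$ attempts follow the pattern and have history $h$. Note that $h$ determines the family used in the next attempt.

Let $\mu$ be the $\rho$-product measure on $2^\Omega$. For $E\subseteq2^\Omega$ and $Y\subseteq\Omega$, let $E^Y$ be the family of sets that agree outside $Y$ with some member of $E$. Define
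$$\Phi_t(Y)=\sum_{h\text{ of length }t}\theta^{|h|}\mu(E_h^Y).$$
This is increasing in $Y$, and $\Phi_0(Y)=1$. Since $\mu(W)=\theta^{|h|}\mu(U)$, the number $\Phi_t(\emptyset)$ is the probability that the first $t$ attempts follow the pattern.

For real $d$, call $Y$ *$(t,d)$-shallow* if for all $t'\le t$ and all $j$,
$$Y\cap Y_{t',j}\ne\emptyset\quad\Longrightarrow\quad j\le d-(t-t')/K.$$
Such a set is also $(t-1,d-1/K)$-shallow. If $Y_{t,j}$ meets $Y_{t',j'}$ with $t'<t$, then for some $z$ we have $j-j'=a_t(z)-a_{t'}(z)\ge r+(t-t')/K$. Hence
$$Y_{t,j}\text{ is }(t-1,j-r)\text{-shallow.}\tag{2}$$
Let $g(d)=2^{2RK2^d}$. Since $K(1-2^{-1/K})\ge1/2$ and $2^r\ge2RK$,
$$g(d)\ge2^{R2^d}g(d-1/K),\qquad g(j-r)\le2^{2^j}.\tag{3}$$

**Claim.** *If $d<k$ and $Y$ is $(t,d)$-shallow, then $\Phi_t(Y)\le\eta^{f_t}g(d)$.*

Taking $Y=\emptyset$ and $d\to-\infty$ gives (∗). We prove the claim by induction on $t$; it is clear for $t=0$. Let $j_0$ be the largest $j$ such that $Y$ meets $Y_{t,j}$, or $-1$ if there is none. If $j_0\ge0$, then $j_0\le d<k$.

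*Case 1: attempt $t$ is a success.* Let $\bar Y=Y\cup\bigcup_{j\le j_0}Y_{t,j}$. By (2), this set is $(t-1,d-1/K)$-shallow. Let $\bar\mu$ be the $\rho$-product measure on subsets of $\Omega\setminus\bar Y$.

Fix a history $h$ of length $t-1$. If $U'\in E_{(h,B)}$, then $U=U'\sqcup B$ lies in $E_h$, and the attempt on $U$ removes $B$. Put $Z=U\setminus\bar Y$. The pair $(Z,B)$ determines $U'\setminus\bar Y$, and
$$\theta^{|B|}\bar\mu(U'\setminus\bar Y)=\theta^{|B\cap\bar Y|}\bar\mu(Z).$$
Therefore
$$\sum_B\theta^{|B|}\mu\big(E_{(h,B)}^{\bar Y}\big)\le\sum_Z\bar\mu(Z)\sum_B\theta^{|B\cap\bar Y|}.$$
On the right, $Z$ ranges over $\{U\setminus\bar Y:U\in E_h\}$, and $B$ ranges over the sets removed from some $U\in E_h$ with $U\setminus\bar Y=Z$.

The blocks $Y_{t,j}$ with $j>j_0$ avoid $\bar Y$. So $Z$ determines $c_j$ and $\mathcal F_j$ for all $j>j_0$. Given $Z$, the set $B$ is thus determined by $F_{j_0+1}\in\mathcal F_{j_0+1}$ together with the choices of $c_j$ and $F_j\subseteq F_{j+1}$ for $j\le j_0$. Also $|B\cap\bar Y|=|F_{j_0+1}|$.

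If $j_0=-1$, the inner sum is therefore at most $1$. Otherwise (1) applies at level $j_0+1\le k$, and the inner sum is at most
$$8^{2^{j_0+1}}\prod_{j=0}^{j_0}\big(R\,2^{2^{j+1}}\big)\le2^{(10+\log_2R)2^{j_0}}\le2^{R2^d}.$$
Summing over $h$ gives $\Phi_t(Y)\le\Phi_t(\bar Y)\le2^{R2^d}\Phi_{t-1}(\bar Y)$. Induction and (3) finish this case.

*Case 2: attempt $t$ is a failure.* Fix $h$ of length $t-1$. Let $D_j$ be the set of all $U\subseteq\Omega$ on which the attempt, with the family determined by $h$, fails at level $j$.

Under $\mu$, condition on all coordinates outside $Y_{t,j}$. This determines whether level $j$ is reached, and if so it determines $\mathcal F_{j+1}$, whose members have size less than $2^{j+1}$. By Lemma 4 and Markov's inequality, each $c$ violates (1) with probability at most $2^{-2^j}$, independently. So $D_j$ has conditional probability at most $2^{-R2^j}$.

For $j>j_0$, the event $D_j$ does not depend on the coordinates in $Y$. Hence
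$$(E_h\cap D_j)^Y\subseteq E_h^{Y\cup Y_{t,j}}\cap D_j,$$
and the right side has measure at most $2^{-R2^j}\mu(E_h^{Y\cup Y_{t,j}})$. The levels $j\le j_0$, if there are any, together contribute at most $\mu(E_h^Y)$.

By (2), the set $Y\cup Y_{t,j}$ is $(t-1,\max\{d-1/K,j-r\})$-shallow. Induction and (3) now give
$$\begin{aligned}\Phi_t(Y)&\le\mathbf 1[j_0\ge0]\,\Phi_{t-1}(Y)+\sum_{j>j_0}2^{-R2^j}\Phi_{t-1}(Y\cup Y_{t,j})\\&\le\eta^{f_t-1}g(d-1/K)\Big(\mathbf 1[j_0\ge0]+\sum_{j\ge0}2^{-(R-1)2^j}\Big).\end{aligned}$$
The last sum is at most $\eta$. If $j_0\ge0$, then $d\ge0$ and $1+\eta\le4\le\eta2^{R2^d}$. So in either case the bracket is at most $\eta2^{R2^d}$, and (3) completes the proof. ∎

## 3. Almost spanning trees

**Proposition 5.** *Let $0<\beta\le\xi\le1/10$. There are $p_0,C>0$ such that the following holds when $C(\Delta+\log n)/n\le p\le p_0$. Let $L_1,\dots,L_N$, where $N\le4np$, be rooted trees of maximum degree at most $\Delta$. Let $V_s\subseteq[n]$, and suppose that*
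$$|V_s|\ge(1-\xi)n,\qquad|L_s|\le|V_s|-\beta n,\qquad\sum_se(L_s)\le(1-8\xi)pn^2/2.$$

*(a) Whp there are edge-disjoint embeddings $\varphi_s:L_s\to G_{n,p}[V_s]$ that send the roots to distinct vertices.*

*(b) If also $np\ge C\Delta\log n$, we may further require the following. Among the indices $s$ with $|L_s|\ge|V_s|-2\beta n$, each vertex lies in $V_s\setminus\varphi_s(L_s)$ for at most $32\beta np$ of them.*

*Proof.* Take $p_0,1/C\ll\delta\ll\beta$ and put $a=\beta n/2$.

**The process.** Give each ordered pair $(u,w)$ of distinct vertices an independent Poisson process of rate $1$ and a clock, initially at $0$. The clock *rings* whenever its reading reaches a point of its process. Let $uw\in G$ if the process of $(u,w)$ or of $(w,u)$ has a point in $[0,p/2]$. Since $1-e^{-p}\le p$, we may assume $G\subseteq G_{n,p}$.

Round $s$ embeds $L_s$. The following notions are fixed at the start of the round.

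- $H$ is the union of the trees already embedded.
- A clock is *late* if its reading exceeds $(1-\xi)p/2$.
- A vertex $u$ is *retired* if more than $\delta n$ clocks $(u,w)$ are late.
- A vertex $w$ is *forbidden for $u$* if $uw\in H$, or $w$ is retired, or $(u,w)$ is late.

Halt if $\Delta(H)>\delta n$ or if more than $\delta n$ vertices are retired. Otherwise each non-retired vertex has at most $3\delta n$ forbidden vertices.

Map the root to the first non-retired $u_s\in V_s$ that has not yet been the image of a root. The *pool* is initially $V_s\setminus\{u_s\}$; call its initial size $m$. List the other vertices of $L_s$ as $x_1,\dots,x_l$, with parents before children. Then $l=e(L_s)\le m-\beta n$.

In *step $j$*, let $u$ be the image of the parent of $x_j$, and run all clocks $(u,w)$ with $w$ in the pool. When $(u,w)$ rings, $w$ is *drawn* and leaves the pool. If $w$ is forbidden for $u$, it is *rejected* and the step continues. Otherwise set $\varphi_s(x_j)=w$ and end the step. Before each step, halt if the round has had more than $\sqrt\delta n$ rejections.

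Rejected vertices also leave the pool, so by memorylessness every draw is uniform in the pool. When step $j$ starts, the number of pool vertices not forbidden for $u$ is at least
$$a_j:=m-j-2\sqrt\delta n\ge a.$$
Given the past, $\varphi_s(x_j)$ is uniform among these vertices, and the duration of the step is exponential with rate at least $a_j$.

**One clock in one round.** Let $\tau=\tau_s(u,w)$ be the time for which $(u,w)$ runs in round $s$, except that $\tau=0$ if $u=u_s$. No clock runs after a halt. Condition on everything before round $s$.

Suppose $x_i$ is the parent of $x_j$. For $(u,w)$ to run in step $j$, three things must happen in turn:

1. $u$ and $w$ survive the first $i-1$ draws;
2. $x_i$ is mapped to $u$;
3. $w$ survives the next $j-i-1$ draws, which start from a pool of size at most $m-i$.

So the expected contribution of step $j$ to $\tau$ is at most
$$\Big(\frac{m-i+1}{m}\Big)^2\cdot\frac1{a_i}\cdot\frac{m-j+1}{m-i}\cdot\frac1{a_j}\le\frac{1+\xi}{m^2}.$$
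Here we used $m-j\ge\beta n$ and $\delta\ll\beta$. Thus $\mathbb E\tau\le(1+\xi)l/m^2$.

Let $0<\lambda\le\delta n/\Delta$, and let $\Gamma_d$ denote a sum of $d$ independent exponentials of mean $1$. Suppose $x_i$ has $d_i$ children. It is mapped to $u$ with probability at most $1/a$. Given this, $\tau$ is stochastically dominated by $\Gamma_{d_i}/a$. Hence
$$\mathbb E[\tau^2e^{\lambda\tau}]\le\sum_i\frac{d_i(d_i+1)}{a^3}\Big(1-\frac\lambda a\Big)^{-d_i-2}\le\frac{4\Delta l}{a^3}.$$
Now use $e^y\le1+y+y^2e^y$ for $y\ge0$, together with $m\ge(1-\xi)n-1$ and $\delta\ll\beta$. This gives
$$\mathbb Ee^{\lambda\tau}\le e^{\lambda\mu_s},\qquad\text{where }\ \mu_s=(1+4\xi)\frac{e(L_s)}{n^2}\ \text{ satisfies }\ \sum_s\mu_s\le(1-4\xi)\frac p2.\tag{4}$$

**A likely event.** Let $\mathcal E$ be the event that all of the following hold:

1. $\Delta(G)\le2np$;
2. no round has more than $\sqrt\delta n$ rejections;
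3. for every vertex of every tree, the steps for its children last at most $\xi p/2$ in total;
4. every round lasts at most $4/\beta$.

Each holds whp. Items 1 and 2 follow from Chernoff's bound, since a round has at most $n$ draws and each is rejected with conditional probability at most $6\delta/\beta$. For item 3, use $\Pr(\Gamma_\Delta>a\xi p/2)\le2^\Delta e^{-a\xi p/4}\le n^{-3}$. For item 4, use $\Pr(\Gamma_n>2n)=e^{-\Omega(n)}$.

On $\mathcal E$, every accepted ring occurs at a reading of at most $p/2$. So all embedded edges lie in $G$, and $\Delta(H)\le2np\le\delta n$ throughout. The embeddings are edge-disjoint by construction. For (a), it remains to show that whp at most $\delta^2n^2$ clocks become late, since then at most $\delta n$ vertices retire.

**Few clocks become late.** Let $\tau'_s=\tau_s$ if round $s$ lasts at most $4/\beta$, and let $\tau'_s=0$ otherwise. For each clock put $Z_0=e^{-\lambda\xi p}$. Put $Z_s=1$ if $Z_{s-1}=1$, and otherwise put
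$$Z_s=\min\{1,\ Z_{s-1}e^{\lambda(\tau'_s-\mu_s)}\}.$$
By (4), this is a supermartingale.

Each vertex is the image of a root at most once. So on $\mathcal E$, a clock that is late after round $s$ has $\sum_{s'\le s}\tau'_{s'}>(1-2\xi)p/2$. By (4), it then has $Z_N=1$.

Let $\Psi_s$ be the sum of $Z_s$ over all clocks. The function $y\mapsto\min\{1,e^y\}$ is $1$-Lipschitz, and at most $n$ clocks run at once. Hence
$$|\Psi_s-\Psi_{s-1}|\le\lambda(4n/\beta+n^2\mu_s)\le6\lambda n/\beta.$$
Take $\lambda=\log(2/\delta^2)/(\xi p)$, which is at most $\delta n/\Delta$ because $np\ge C\Delta$. Then $\Psi_0\le\delta^2n^2/2$, and Azuma's inequality gives
$$\Pr(\Psi_N>\delta^2n^2)\le\exp\big(-\Omega(n^2/(N\lambda^2))\big)\le e^{-\Omega(np)}=o(1).$$
This proves (a).

**Part (b).** Now we may take $\lambda=3\log n/(\xi p)$. Then $\mathbb E\Psi_N\le1/n$, so whp no clock is ever late.

Consider a round with $|L_s|\ge|V_s|-2\beta n$ that starts with no late clock, and fix $w$ in its pool. The probability that the round is completed without drawing $w$ is at most $(m-l)/m\le3\beta$.

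For $w$ to be rejected in step $j$, the parent of $x_j$ must be mapped into $N_H(w)$. This has probability at most $\delta n/a$ unless the parent is the root. The clock to $w$ must then ring before all clocks to non-forbidden pool vertices, which has conditional probability at most $1/a$. So $w$ is rejected with probability at most $\delta n^2/a^2+\Delta/a\le\beta$.

Thus such a round is completed with $w$ uncovered with conditional probability at most $4\beta$. Since $N\le4np$, Chernoff's bound and a union bound over $w$ give (b). ∎

### Two reductions and the proof of Theorem 2

In both Theorems 1 and 2 we may assume $\varepsilon\le1/2$. We make two further reductions, similar to those in [FS].

First, it suffices to treat $p\le p_0$ for some $p_0=p_0(\varepsilon)>0$. For general $p$, let $k=\lceil1/p_0(\varepsilon/2)\rceil$ and randomly split $G_{n,p}$ into $k$ edge-disjoint graphs, each distributed as $G_{n,p/k}$. Split the trees greedily into $k$ groups, each with at most
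$$\frac1k\sum_se(T_s)+n\le(1-\varepsilon/2)\frac pk\cdot\frac{n^2}2$$
edges. Apply the result with $\varepsilon/2$ to each group. This only changes $C$.

Second, we may assume $N\le3np$. Discard one-vertex trees. While two trees have at most $n/4$ vertices each, merge them by identifying a leaf of one with a leaf of the other. This preserves the hypotheses, and a packing of the new trees gives one of the old. At the end, all but at most one of the trees have more than $n/4$ vertices.

Theorem 2 now follows from Proposition 5(a) with $L_s=T_s$, $V_s=[n]$ and $\beta=\xi=\varepsilon/8$. ∎

## 4. Two lemmas

The first lemma gives a vertex-spread embedding in the sense of [PSSS]. As in [ABHP], an independent set is embedded last, by a matching. Put $\gamma=1/500$.

**Lemma 6.** *There is an absolute constant $C_0$ with the following property. Let $S$ be a rooted tree with $m\ge2$ vertices and maximum degree at most $\Delta$, where $m\ge C_0\Delta\log m$. Let $H$ be a graph on an $m$-set $W$ with $\Delta(H)\le\gamma m$. Let $u\in W$, and let $Q\subseteq W$ have size at most $\gamma m$. Then there is a random bijection $\psi:V(S)\to W$ such that:*

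1. *the root is mapped to $u$, and no edge is mapped into $H$;*
2. *every non-root vertex mapped into $Q$ has at most one child;*
3. *any $t$ distinct non-root vertices receive prescribed images with probability at most $(C_0/m)^t$.*

*Proof.* Taking $C_0$ large forces $m$ to be large and $\Delta\le\gamma m$. At least $(m-1)/2$ non-root vertices have at most one child. Choose an independent set $I$ of these, of size $k\ge m/5$.

Map the root to $u$. Embed the other vertices outside $I$ with parents before children. Map each to a uniformly random unused vertex outside $Q$, avoiding the $H$-neighbours of its parent's image if the parent is not in $I$. There are always at least $k-2\gamma m\ge m/6$ choices.

For $v\in W$, let $Z_v$ be the sum of the degrees of the non-root vertices so far mapped into $N_H(v)$. Each vertex lands there with conditional probability at most $6\gamma$. Since $e^y-1\le(e-1)y$ on $[0,1]$, we get $\mathbb Ee^{Z_v/\Delta}\le e^{21\gamma m/\Delta}$. Therefore
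$$\Pr(Z_v>24\gamma m)\le e^{-3\gamma m/\Delta}\le\frac1{2m}.$$
Condition on the event that $Z_v\le24\gamma m$ for all $v$, which has probability at least $1/2$.

Join $x\in I$ to an unused vertex $v$ if no neighbour of $x$ is mapped into $N_H(v)$. In this $k\times k$ bipartite graph, each vertex has at most $25\gamma m\le k/4$ non-neighbours on the other side. Complete $\psi$ with a uniformly random perfect matching. We check that one exists and that it contains any $t$ given disjoint edges with probability at most $(256e/k)^t$.

Repeated use of Hall's theorem gives $\lceil k/4\rceil$ edge-disjoint perfect matchings. By the Egorychev–Falikman theorem [EF], a $d$-regular $k\times k$ bipartite graph has at least $k!(d/k)^k$ perfect matchings. So for $t>k/4$ the probability is at most $4^k(k-t)!/k!\le(256e/k)^t$.

For $t\le k/4$, condition on the first $t-1$ edges and let $xv$ be the last. A perfect matching containing all $t$ edges has at least $k-t-k/2\ge k/4$ further edges $yw$ for which $xv,yw$ can be replaced by $xw,yv$. The resulting matching determines the original one. So $xv$ has conditional probability at most $4/k$, and induction gives the bound $(4/k)^t$.

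Now prescribe the images of $t_1$ non-root vertices outside $I$ and $t_2$ vertices in $I$. They are all attained with probability at most $2(6/m)^{t_1}(1280e/m)^{t_2}$, which gives property 3. ∎

The second lemma will turn vertex spread into edge spread.

**Lemma 7.** *Let $F$ be a finite set and let $\sigma:F\to[0,\infty)$. Let $\mathcal W$ be a set of words of equal length over $F\cup\{*\}$. Suppose each word contains each $e\in F$ exactly once, at a position denoted $t(e)$. Let $h_t(e)\ge0$ be numbers that depend on the word only through its first $t-1$ letters. If every word satisfies $\sum_{t\le t(e)}h_t(e)\le\sigma(e)$ for all $e$, then*
$$\sum_{\mathcal W}\prod_{e\in F}h_{t(e)}(e)\le\prod_{e\in F}\sigma(e).$$

*Proof.* Use induction on the length. We may assume that $\mathcal W$ and $F$ are non-empty, so that $\sigma'=\sigma-h_1\ge0$. Splitting by the first letter bounds the sum by
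$$\prod_e\sigma'(e)+\sum_eh_1(e)\prod_{e'\ne e}\sigma'(e')\le\prod_e\big(\sigma'(e)+h_1(e)\big).\qquad∎$$

## 5. Proof of Theorem 1

Choose $p_0,1/C\ll\alpha\ll\varepsilon$ such that $K=\alpha^{-2}$ is an integer, and put $\beta=\alpha^2$. By the reductions in Section 3, assume $p\le p_0$ and $N\le3np$. Take independent random graphs $G_1$ and $G_2$, of densities $p_1=(1-\varepsilon/4)p$ and $p_2=\varepsilon p/4$, with $G_1\cup G_2\subseteq G_{n,p}$.

### 5.1 The first stage

Call $s$ *large* if $|T_s|>(1-\beta)n$. Extend each such tree to $n$ vertices by attaching a path at a leaf. This adds at most $3\beta pn^2$ edges, so the total is at most $(1-\varepsilon/2)p_1n^2/2$.

By [FS, Lemma 2.2], each $n$-vertex tree $T_s$ is the union of two subtrees $L_s$ and $S_s$ that share exactly one vertex and satisfy $\alpha n\le|S_s|\le2\alpha n$. Root both at the shared vertex.

Put $b=K\Delta$ and $M=\lceil3np/b\rceil$. Then $3C\alpha^2\log n\le M\le4np/b$. Divide the large indices into *batches* $J_1,\dots,J_M$, each of size at most $b$ and possibly empty.

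Choose sets $P_1,\dots,P_M\subseteq[n]$ of size $\lceil2\alpha n\rceil$ such that each pair of vertices lies in at most $10\alpha^2M$ of them. Independent uniformly random sets have this property whp, by Chernoff's bound.

For $s\in J_i$, choose $R_s\subseteq P_i$ of size $|S_s|-1-\lceil\beta n\rceil$ and put $V_s=[n]\setminus R_s$. Then $|L_s|=|V_s|-\lceil\beta n\rceil$. For $s$ not large, put $L_s=T_s$, with any root, and $V_s=[n]$.

Apply Proposition 5 to $G_1$ with $\xi=\varepsilon/16$. Condition on an outcome of $G_1$ for which its conclusions hold, and fix the embeddings $\varphi_s$ and the distinct root images $u_s$. For large $s$ put
$$U_s=(V_s\setminus\varphi_s(L_s))\cup\{u_s\},\qquad W_s=R_s\cup U_s.$$
Then $|W_s|=|S_s|$ and $|U_s|\le2\beta n$. Each vertex lies in at most $33\beta np$ of the sets $U_s$. It remains to embed each $S_s$ onto $W_s$, with its root at $u_s$, keeping all edges distinct.

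Define
$$\nu_i(v)=\begin{cases}b&\text{if }v\in P_i,\\ |\{s\in J_i:v\in U_s\}|&\text{otherwise.}\end{cases}$$
In either case, $v$ lies in at most $\nu_i(v)\le b$ of the sets $W_s$ with $s\in J_i$. For a pair $uv$ put
$$\nu_i(uv)=\min\{\nu_i(u),\nu_i(v)\},\qquad w_i(uv)=1+\lceil\nu_i(uv)/\Delta\rceil\le K+1.$$
Treating separately the indices $i$ with $u,v\in P_i$, we get
$$\sum_iw_i(uv)\le2M+\frac{10\alpha^2Mb+66\beta np}{\Delta}\le\frac{114\,\alpha^2np}{\Delta}.\tag{5}$$

### 5.2 Completing one batch

Let $H_0$ be a graph on $[n]$. A *completion of $J_i$ avoiding $H_0$* is the edge set of a union of edge-disjoint copies of the trees $S_s$, $s\in J_i$, in $K_n-H_0$, where the copy of $S_s$ has vertex set $W_s$ and root $u_s$.

**Lemma 8.** *If $\Delta(H_0)\le2np$, the family of these completions is $qw_i$-spread. Here $q=C_1\Delta/(\alpha n)$ and $C_1$ is an absolute constant.*

*Proof.* Drop the index $i$ and put $a=10/\gamma$.

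**The random completion.** Embed the trees of the batch in increasing order of $s$, using Lemma 6. Let $d_s(u)$ be the number of children of the vertex of $S_s$ mapped to $u$, or $0$ if $u\notin W_s$. Summing over the trees of the batch already embedded, define
$$\Lambda(u)=\sum_{s'}d_{s'}(u),\qquad\Lambda(u,v)=\sum_{s':\,v\in W_{s'}}d_{s'}(u).$$
To embed $S_s$, take
$$Q=\{u\in W_s:u\notin P\text{ or }\Lambda(u)>ab\}.$$
Let $H$ consist of the following pairs inside $W_s$:

- the edges of $H_0$;
- the edges already used by the batch;
- the pairs $uv$ with $v\notin P$ and $\Lambda(u,v)>a\nu(v)$.

By Lemma 6(2), and since the root images are distinct, we have at all times
$$\Lambda(u)\le(a+1)\nu(u)+2\Delta.\tag{6}$$
Indeed, for $u\in P$ the first value of $\Lambda(u)$ above $ab$ is at most $ab+\Delta$. From then on, and from the start if $u\notin P$, each tree containing $u$ adds at most $1$. The only possible exception is one tree rooted at $u$.

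We check the hypotheses of Lemma 6. Since $\sum_u\Lambda(u)\le2\alpha nb$ and $W_s\setminus P\subseteq U_s$,
$$|Q|\le2\beta n+2\alpha n/a\le\gamma\alpha n.$$
Since $\sum_u\Lambda(u,v)\le2\alpha n\,\nu(v)$, the pairs of the third type form a graph of maximum degree at most $2\alpha n/a+2\beta n$. Using (6) for the second type,
$$\Delta(H)\le2np+\big((a+2)b+2\Delta\big)+2\alpha n/a+2\beta n\le\gamma\alpha n.$$
Finally, $|S_s|\ge\alpha n\ge C_0\Delta\log n$. So the procedure always produces a completion.

Put $\kappa=C_0/(\alpha n)$, and direct tree edges from parent to child. The random completion has two properties.

**(i)** Any $t$ distinct non-root vertices of the trees receive prescribed images with probability at most $\kappa^t$. This follows by applying Lemma 6(3) to each tree, conditionally on the earlier ones.

**(ii)** If an edge of $S_s$ is mapped to the arc $(u,v)$, then
$$\sum_{s'\in J:\ s'\le s,\ v\in W_{s'}}d_{s'}(u)\le(a+1)\nu(uv)+2\Delta.$$
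If $\nu(u)\le\nu(v)$, this follows from (6). Otherwise $v\notin P$, and it follows because $uv\notin H$ when $S_s$ was embedded.

**The spread bound.** Fix a set of edges of $K_n$ and an orientation $F$ of it. List the edges of the trees of the batch, tree by tree, with each edge before those below it.

To an outcome that uses every arc of $F$, associate a word as follows. Its $t$-th letter is the image of the $t$-th edge if that arc lies in $F$, and is $*$ otherwise. Each arc of $F$ occurs exactly once. Let $\mathcal W$ be the set of words that arise.

Suppose the $t$-th edge goes from $x$ to $y$ in $S_s$. Call $x$ *pinned* if it is the root or an end of an earlier edge whose letter is not $*$. In that case the first $t-1$ letters determine its image. For $e=(u,v)\in F$ put
$$h_t(e)=\begin{cases}\kappa&\text{if $x$ is pinned with image $u$, and }v\in W_s,\\ \kappa^2&\text{if $x$ is not pinned and }u,v\in W_s,\\0&\text{otherwise.}\end{cases}$$
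A letter other than $*$ prescribes the image of one new non-root vertex if $x$ is pinned, and of two otherwise. So by (i), each word has probability at most $\prod_eh_{t(e)}(e)$.

At most $2\alpha n\,\nu(uv)$ edges belong to trees with $u,v\in W_s$. Together with (ii), this shows that every word in $\mathcal W$ satisfies
$$\sum_{t\le t(e)}h_t(e)\le\kappa\big((a+1)\nu(uv)+2\Delta\big)+2\alpha n\kappa^2\nu(uv)\le\tfrac12q\,w(uv),$$
where we take $C_1=2C_0(a+1+2C_0)$.

By Lemma 7, all arcs of $F$ are used with probability at most $\prod_{(u,v)\in F}\frac12q\,w(uv)$. Summing over the $2^{|F|}$ orientations proves the lemma. ∎

### 5.3 Completing all batches

Apply Theorem 3 to $G_2$, with $X=E(K_n)$, $\ell=n^2$, the weights $w_i$, and $K+1$ in place of $K$.

Given $A_1,\dots,A_{i-1}$, let $H_0$ consist of $A_1\cup\dots\cup A_{i-1}$ and all edges used in the first stage. If $\Delta(H_0)\le2np$, let $\mathcal H_i(A_1,\dots,A_{i-1})$ be the family of completions of $J_i$ avoiding $H_0$. Otherwise let it be $\{\emptyset\}$. In both cases the family is $qw_i$-spread.

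By (5), the density that Theorem 3 requires is at most
$$C_*\frac{C_1\Delta}{\alpha n}\log^2(K+1)\Big(\frac{114\alpha^2np}{\Delta}+2(K+1)\log n\Big)\le C_*C_1\log^2(\alpha^{-2}+1)\Big(114\alpha+\frac{4}{\alpha^3C}\Big)p.$$
This is at most $p_2$, because $1/C\ll\alpha\ll\varepsilon$. So whp $G_2$ contains suitable sets $A_1,\dots,A_M$.

Whp we also have $\Delta(G_1\cup G_2)\le2np$. Then every graph $H_0$ that arises has maximum degree at most $2np$. Hence each $A_i$ is a completion of $J_i$ that avoids all previously used edges. Together with the embeddings $\varphi_s$, these completions give edge-disjoint copies of $T_1,\dots,T_N$ in $G_{n,p}$. ∎
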